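# Cube sections, the reverse Alexandrov–Fenchel inequality, and the Wills functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three sharp inequalities for intrinsic volumes. First, every intrinsic volume of an $n$-dimensional central section of a cube is at least that of the $n$-cube. This extends Vaaler's theorem from volume to all intrinsic volumes. Second, we prove the reverse Alexandrov–Fenchel inequality conjectured by Betke–Weil and Böröczky–Hug, including its equality cases. Third, we find the optimal Brunn–Minkowski exponent of the Wills functional in every dimension.

## 1. Results

A convex body is a nonempty compact convex set. Let $B$ be the Euclidean unit ball of $\mathbb R^n$ and $\kappa_n$ its volume. The *Wills functional* of a convex body $K$ is the sum of its intrinsic volumes, $W(K)=\sum_kV_k(K)$.

Alonso-Gutiérrez, Hernández Cifre and Yepes Nicolás [1] studied $W$ through Hadwiger's formula $W(K)=\int e^{-\pi\operatorname{dist}(x,K)^2}dx$ [10]. They proved an extremal property of the cube, as well as upper and lower bounds for $W$ under Minkowski addition. Such estimates control the sum of the $V_k$, but they do not give sharp bounds for the individual terms. Our first two theorems are sharp for each term separately.

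### Sections of the cube

Let $Q^m=[-\frac12,\frac12]^m$, and let $H\subset\mathbb R^m$ be an $n$-dimensional linear subspace. Vaaler [16] proved that $V_n(Q^m\cap H)\ge1$. Ivanov conjectured the corresponding bound for surface area, $V_{n-1}(Q^m\cap H)\ge n$. Karasev [13] proved it in low dimensions, and Zwierzyński [17] recently proved it in all dimensions.

We know of no previous sharp bound for $1\le k\le n-2$. Combining Vaaler's theorem with the isoperimetric inequality for $V_k$ loses a factor $2^{n/4+o(n)}$ when $k=n/2$.

Write $e_k$ for the $k$-th elementary symmetric function.

**Theorem A.** *For every $n$-dimensional linear subspace $H\subset\mathbb R^m$ and every $1\le k\le n$,*
$$V_k(Q^m\cap H)\ \ge\ \binom nk=V_k(Q^n),$$
*with equality if and only if $H$ is a coordinate subspace. More generally, if $M$ is a real $m\times n$ matrix of rank $n$ with singular values $\sigma_1,\dots,\sigma_n$, then*
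$$V_k\big(\{x\in\mathbb R^n:\|Mx\|_\infty\le\tfrac12\}\big)\ \ge\ e_k(\sigma_1^{-1},\dots,\sigma_n^{-1}).\tag{1}$$

By (1) and interlacing of singular values, every $n$-dimensional central section of a box with sides $a_1\le\dots\le a_m$ has $V_k\ge e_k(a_1,\dots,a_n)$. This bound is attained by a coordinate section.

### The reverse Alexandrov–Fenchel inequality

For a multi-index $\alpha=(\alpha_1,\dots,\alpha_m)$, let $V_\alpha(K_1,\dots,K_m)$ be the coefficient of $t^\alpha$ in $W(t_1K_1+\dots+t_mK_m)$. If $k=\sum_i\alpha_i\le n$, then in terms of mixed volumes,
$$V_\alpha(K_1,\dots,K_m)=\frac{n!}{\alpha_1!\cdots\alpha_m!\,(n-k)!\,\kappa_{n-k}}\,V\big(K_1[\alpha_1],\dots,K_m[\alpha_m],B[n-k]\big).$$

**Theorem B.** *For all convex bodies $K_1,\dots,K_m\subset\mathbb R^n$ and all $\alpha$ with $\sum_i\alpha_i\le n$,*
$$V_\alpha(K_1,\dots,K_m)\ \le\ V_{\alpha_1}(K_1)\cdots V_{\alpha_m}(K_m).$$
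*If $1\le\alpha_i\le\dim K_i$ for all $i$, equality holds if and only if the affine hulls of the $K_i$ are pairwise orthogonal.*

When $\sum_i\alpha_i=n$, the inequality reads
$$\binom n{\alpha_1,\dots,\alpha_m}V(K_1[\alpha_1],\dots,K_m[\alpha_m])\le\prod_iV_{\alpha_i}(K_i),$$
and orthogonality forces $\dim K_i=\alpha_i$. This is Conjecture 1.1 of Böröczky and Hug [5], which goes back to Betke and Weil [3]. It was known in the following cases:

- in the plane [3];
- for $\alpha=(1,n-1)$ [4];
- when all but one of the bodies are zonoids, or when $\alpha_1=1$ and $K_3,\dots,K_m$ are zonoids [5], extending [2, 11].

**Corollary.** *For all convex bodies $K,L\subset\mathbb R^n$ and every ellipsoid $\mathcal E$,*
$$W(K+L)\le W(K)\,W(L),$$
$$\operatorname{vol}(\mathcal E)\operatorname{vol}(\mathcal E+K+L)\le\operatorname{vol}(\mathcal E+K)\operatorname{vol}(\mathcal E+L).$$

The second inequality is of Plünnecke–Ruzsa type. It was known when $K$ or $L$ is a zonoid, and for $n\ge3$ it fails if $\mathcal E$ is replaced by an arbitrary convex body; see [9].

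### The Brunn–Minkowski exponent of $W$

It is shown in [1] that $\log W$ is concave under Minkowski combinations and that $W^{1/3}$ is concave in the plane. It is also observed there that $W^{1/n}$ is not concave in general. No positive exponent was obtained for $n\ge3$.

**Theorem C.** *Let $n\ge2$ and $p>0$. The inequality*
$$W\big((1-\lambda)K+\lambda L\big)^p\ge(1-\lambda)W(K)^p+\lambda W(L)^p$$
*holds for all convex bodies $K,L\subset\mathbb R^n$ and all $\lambda\in[0,1]$ if and only if*
$$p\le p_n:=1-\frac{\Gamma(\frac n2)^2}{\Gamma(\frac{n-1}2)\,\Gamma(\frac{n+1}2)}.$$
*Moreover, $\frac1{2n-1}<p_n<\frac1{2n-2}$.*

For example, $p_2=1-2/\pi$ and $p_3=1-\pi/4$.

The question raised in [1] of whether the cube *maximizes* every $V_k$ among symmetric bodies in John position is not settled here.

## 2. Notation and standard facts

For a square matrix $Z$, let $e_k(Z)$ be the coefficient of $t^k$ in $\det(I+tZ)$.

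For a $k$-face $F$ of a polytope $P\subset\mathbb R^n$, we use the following notation:

- $|F|$ is its $k$-dimensional volume;
- $\Pi_F$ is the orthogonal projection onto its direction space $\operatorname{lin}(F-F)$;
- $T_F$ is the restriction of $\Pi_FT$ to that space, for a matrix $T$;
- $N(F,P)$ is its normal cone;
- $\gamma(F,P)=\int_{N(F,P)}e^{-\pi|y|^2}d\mathcal H^{n-k}(y)$ is its external angle.

Then $V_k(P)=\sum_{\dim F=k}\gamma(F,P)|F|$. We use four standard facts.

**(F1)** The $V_k$ are continuous, monotone, isometry-invariant valuations, independent of the ambient dimension. For $k\ge1$, the functional $V_k^{1/k}$ is concave under Minkowski combinations, and $V_k$ is strictly monotone on full-dimensional bodies [15]. Also $W(K\times L)=W(K)W(L)$ [10].

**(F2)** The Gaussian form of Kubota's formula, due to Tsirelson, is $V_k(K)=c_k\,\mathbb E\operatorname{vol}_k(\mathbf GK)$. Here $\mathbf G$ is a standard Gaussian $k\times n$ matrix and $c_k>0$. Hence, for $A\in GL_n$,
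$$V_k(AK)=c_k\int\operatorname{vol}_k(ZK)\,\varphi_A(Z)\,dZ,$$
where $\varphi_A$ is the Gaussian density of $\mathbf GA$. It follows that $A\mapsto V_k(AK)$ is real-analytic on $GL_n$, and that all its derivatives depend continuously on $K$.

**(F3)** If $Z_0,Z_1:\mathbb R^n\to\mathbb R^k$ are linear and $\operatorname{rank}Z_1\le1$, then $s\mapsto\operatorname{vol}_k((Z_0+sZ_1)K)$ is convex (Rogers–Shephard [14]).

**(F4)** Let $P$ be a homogeneous polynomial of degree $n\ge2$ in which every monomial of degree $n$ has a positive coefficient. Suppose that each partial derivative of order $n-2$ is a quadratic form with at most one positive eigenvalue. Then $P^{1/n}$ is concave on the positive orthant (Brändén–Huh [6, §2]). By the Alexandrov–Fenchel inequality, volume polynomials of full-dimensional convex bodies satisfy these hypotheses [6, §4].

## 3. Intrinsic volumes of linear images

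For a polytope $P$ and a symmetric positive definite matrix $T$, set
$$\Lambda_k(P,T)=\sum_{\dim F=k}\gamma(F,P)\,|F|\,\det T_F .$$
Note that $\Lambda_k(P,I)=V_k(P)$.

**Lemma 1.** $V_k(TP)\ge\Lambda_k(P,T)$.

*Proof.* Equality holds for $k=0$ and $k=n$, so let $1\le k\le n-1$.

*Step 1: extension to convex bodies.* Let $K$ be a convex body. Each $w\in\mathbb R^n$ has a unique representation $w=Tx+y$ with $x\in K$ and $y$ in the normal cone of $K$ at $x$. Indeed, this condition says that $x$ minimizes $\frac12\langle Tx,x\rangle-\langle w,x\rangle$ over $K$. Put
$$J(K,T)=\int_{\mathbb R^n}e^{-\pi|y(w)|^2}dw .$$
The minimizer depends continuously on $K$, and $|y(w)|\ge|w|-\max_{x\in K}|Tx|$. So $J(K,T)$ is continuous in $K$ by dominated convergence.

For a polytope, the sets $T(\operatorname{relint}F)+N(F,P)$ partition $\mathbb R^n$. The map $(x,y)\mapsto Tx+y$ on $F\times N(F,P)$ has Jacobian $\det T_F$. Therefore
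$$J(P,tT)=\sum_{l=0}^nt^l\Lambda_l(P,T)\qquad(t>0).$$
By approximation, $J(K,tT)$ is a polynomial in $t$ for every $K$. Its coefficients $\Lambda_l(K,T)$ are continuous in $K$, and $\Lambda_l(K,I)=V_l(K)$.

It now suffices to prove $V_k(TK)\ge\Lambda_k(K,T)$ for $K$ of class $C^\infty_+$. Let $h$ be the support function of such a body. The map $y\mapsto T\nabla h(y)+y$ is a bijection from $\mathbb R^n\setminus\{0\}$ onto the complement of $TK$. Changing variables and comparing coefficients gives
$$\Lambda_k(K,T)=\int e_k\big(TD^2h(y)\big)e^{-\pi|y|^2}dy.\tag{2}$$

*Step 2: interpolation.* For $s\ge0$, put
$$A=I+sT,\qquad X_s(y)=T\nabla h(Ay),\qquad S=D^2h(Ay).$$
Then $DX_s=TSA$ and $\partial_sX_s=TSTy$. Define
$$f(s)=\int e_k(DX_s)\,e^{-\pi|y|^2}dy .$$
The function $e_k(DX_s)$ and its $s$-derivative are homogeneous of degree $-k>-n$ in $y$, so we may differentiate under the integral.

By (2), $f(0)=\Lambda_k(K,T)$. By homogeneity of $h$, as $s\to\infty$,
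$$DX_s(y)\to TD^2h(Ty)T=D^2h_{TK}(y),$$
with a uniform bound $C/|y|$. Hence $f(s)\to\Lambda_k(TK,I)=V_k(TK)$. It remains to show that $f'\ge0$.

Let
$$\mathcal N(Z)=\sum_{i=0}^{k-1}(-1)^ie_{k-1-i}(Z)Z^i.$$
This is the coefficient of $t^{k-1}$ in the adjugate of $I+tZ$. Thus $de_k(Z)=\operatorname{tr}(\mathcal N(Z)\,dZ)$. Piola's identity, applied to $y\mapsto y+tX_s(y)$, gives $\sum_b\partial_b\,\mathcal N(DX_s)_{ba}=0$. Integrating by parts,
$$f'(s)=2\pi\int\big\langle y,\ \mathcal N(TSA)\,TSTy\big\rangle e^{-\pi|y|^2}dy .$$
The boundary term on the sphere $|y|=\varepsilon$ is $O(\varepsilon^{n-k})$ and vanishes in the limit.

Since $AT=T+sT^2$ is positive definite, the matrix $Z=S^{1/2}ATS^{1/2}$ is positive semidefinite. It has the same characteristic polynomial as $TSA$, and
$$(TSA)^iTS=TS^{1/2}Z^iS^{1/2}\qquad(i\ge0).$$
So the inner product in the last integral equals
$$\big\langle S^{1/2}Ty,\ \mathcal N(Z)S^{1/2}Ty\big\rangle .$$
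Each eigenvalue of $\mathcal N(Z)$ is $e_{k-1}$ of $n-1$ of the eigenvalues of $Z$, and hence is nonnegative. Therefore $f'\ge0$. ∎

Lemma 1 implies a Schläfli-type formula: when $V_k$ is differentiated, the derivatives of the external angles cancel. Formulas of this kind go back to Schläfli, Regge, and Cheeger–Müller–Schrader [8].

**Lemma 2.** *For a polytope $P$ and a smooth path $A_s$ in $GL_n$,*
$$\frac d{ds}V_k(A_sP)=\sum_{\dim F=k}\gamma(A_sF,A_sP)\,\frac d{ds}|A_sF| .$$

*Proof.* Replacing $P$ by a linear image, it is enough to consider $s=0$ with $A_0=I$. By polar decomposition and rotation invariance, we may assume that $A_s$ is positive definite.

By Lemma 1, the smooth function $V_k(A_sP)-\Lambda_k(P,A_s)$ is nonnegative. It vanishes at $s=0$, so its derivative vanishes there. Finally, at $s=0$,
$$|F|\,\frac d{ds}\det(A_s)_F=|F|\operatorname{tr}(\Pi_F\dot A_0)=\frac d{ds}|A_sF|.\qquad∎$$

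## 4. Proof of Theorem A

Vaaler compared the uniform measure on the cube with a Gaussian measure, using Kanter's notion of peakedness [12]. We use a geometric version of this idea and give the slabs defining the section independent Rayleigh widths. Lemma 3 shows that this cannot increase $V_k$ on average. Proposition 5 shows that the average is exactly $\binom nk$.

**Lemma 3.** *Let $L=-L$ be a nonempty closed convex set, let $v\in\mathbb R^n$, and let $k\ge1$. Suppose that*
$$L_{a,b}=\{x\in L:-a\le\langle x,v\rangle\le b\}$$
*is bounded for all $a,b\ge0$. Then $r\mapsto V_k(L_{r,r})$ is concave on $(0,\infty)$.*

*Proof.* The valuation property gives
$$V_k(L_{a,b})=V_k(L_{a,0})+V_k(L_{0,b})-V_k(L_{0,0}).$$
Since $L_{a,0}=-L_{0,a}$, it follows that
$$V_k(L_{a,b})=\tfrac12\big(V_k(L_{a,a})+V_k(L_{b,b})\big).$$
With $c=(a+b)/2$, we have $\frac12L_{a,b}+\frac12(-L_{a,b})\subset L_{c,c}$. By (F1), $V_k(L_{c,c})\ge V_k(L_{a,b})$. So the function is midpoint concave. Being monotone, it is concave. ∎

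The next identity is the main step. It evaluates exactly a weighted sum of solid angles that individually have no elementary formula in general.

**Lemma 4.** *Let $v_1,\dots,v_j\in\mathbb R^n$ be linearly independent, with Gram matrix $G$. For $\epsilon\in\{\pm1\}^j$, let $\gamma_\epsilon$ be the normalized solid angle of the cone $\operatorname{pos}(\epsilon_1v_1,\dots,\epsilon_jv_j)$ in its linear span. If $g$ is a standard Gaussian vector in $\mathbb R^n$, then*
$$\sum_\epsilon\gamma_\epsilon\ \mathbb E\prod_{i=1}^j\big(\epsilon_i\langle g,v_i\rangle\big)_+=(2\pi)^{-j/2}\sqrt{\det G}.\tag{3}$$

*Proof.* The vector $x=(\langle g,v_i\rangle)_i$ has law $N(0,G)$. Write an independent standard Gaussian vector in the span of the $v_i$ as $\sum_iy_iv_i$. Then $y$ has law $N(0,G^{-1})$, and $\gamma_\epsilon=\mathbb P(\operatorname{sign}y=\epsilon)$. The joint density of $(x,y)$ is
$$\varphi(x,y)=(2\pi)^{-j}\exp\big(-\tfrac12\langle G^{-1}x,x\rangle-\tfrac12\langle Gy,y\rangle\big).$$
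Thus (3) is the assertion that
$$\int\varphi(x,y)\prod_i|x_i|\mathbf 1_{\{x_iy_i>0\}}\,dx\,dy=\int\varphi(x,0)\,dx.\tag{4}$$

Consider the formally self-adjoint operator $\mathcal L=\partial_x\partial_y-xy$ on $\mathbb R^2$. Let $\mathcal L_i$ be its copy acting on $(x_i,y_i)$. For every $G$,
$$\sum_i\mathcal L_i\varphi=\big(\langle G^{-1}x,Gy\rangle-\langle x,y\rangle\big)\varphi=0.\tag{5}$$

Let $\delta$ be Lebesgue measure on the line $\{y=0\}\subset\mathbb R^2$. For $b\in[0,1]$, define a function and a measure on $\mathbb R^2$ by
$$\psi_b(x,y)=|x|e^{-bxy}\mathbf 1_{\{xy>0\}},\qquad\mu_b=(1-b^2)\psi_b+b\,\delta .$$
In the sense of tempered distributions,
$$\partial_y\psi_b=-bx\psi_b+x\delta,\qquad\partial_x(x\psi_b)=(2-bxy)\psi_b,\qquad\partial_x(x\delta)=\delta .$$
Consequently,
$$\mathcal L\psi_b=-2b\psi_b-(1-b^2)xy\,\psi_b+\delta=\partial_b\mu_b .$$
Since $\mathcal L\delta=0$, we obtain $\mathcal L\mu_b=(1-b^2)\,\partial_b\mu_b$.

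The function $\varphi$ is a Schwartz function, and $0\le\psi_b\le|x|$. So $\Phi(b)=\int\varphi\,d\mu_b^{\otimes j}$ is continuously differentiable on $[0,1]$. By the product rule and (5),
$$(1-b^2)\,\Phi'(b)=\int\sum_i\mathcal L_i\varphi\ d\mu_b^{\otimes j}=0 .$$
Hence $\Phi(0)=\Phi(1)$, which is (4). ∎

Now let $U$ be an $m\times n$ matrix with $U^{\mathsf T}U=I$, and let $v_1,\dots,v_m$ be its rows. Thus $\sum_i\langle x,v_i\rangle^2=|x|^2$. For $r\in(0,\infty)^m$, define the polytope
$$K(r)=\{x\in\mathbb R^n:|\langle x,v_i\rangle|\le r_i\ \text{ for all }i\}.$$
Let $R_1,\dots,R_m$ be independent with $\mathbb P(R_i>r)=e^{-\pi r^2}$ for $r\ge0$. Then $\mathbb ER_i=\frac12$.

**Proposition 5.** *For every positive definite $T$, we have $\mathbb E\,\Lambda_k(K(R),T)=e_k(T)$. In particular, $\mathbb E\,V_k(K(R))=\binom nk$.*

*Proof.* Put $j=n-k$. Almost surely, the constraints active at any point of $K(R)$ have linearly independent normals. Indeed, a dependence would force $R$ to satisfy one of finitely many nontrivial linear equations.

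So the relative interiors of the $k$-faces are exactly the nonempty sets
$$F_{S,\epsilon}=\{x:\ \epsilon_i\langle x,v_i\rangle=R_i\ \ (i\in S),\quad|\langle x,v_i\rangle|<R_i\ \ (i\notin S)\}.$$
Here $|S|=j$, the vectors $(v_i)_{i\in S}$ are independent, and $\epsilon\in\{\pm1\}^S$. The normal cone of such a face is $\operatorname{pos}(\epsilon_iv_i:i\in S)$, so its external angle $\gamma_{S,\epsilon}$ is not random. Let $G_S$ be the Gram matrix of $(v_i)_{i\in S}$.

Condition on $R_i=r_i$ for $i\in S$. A point $x$ of the corresponding affine subspace belongs to $F_{S,\epsilon}$ with probability $\prod_{i\notin S}e^{-\pi\langle x,v_i\rangle^2}$. Integrate against the densities $2\pi r_ie^{-\pi r_i^2}$, $i\in S$. The map $x\mapsto(\epsilon_i\langle x,v_i\rangle)_{i\in S}$ has Jacobian $\sqrt{\det G_S}$, so the coarea formula gives
$$\begin{aligned}
\mathbb E|F_{S,\epsilon}|&=\sqrt{\det G_S}\int_{\mathbb R^n}\prod_{i\in S}2\pi\big(\epsilon_i\langle x,v_i\rangle\big)_+\,e^{-\pi|x|^2}dx\\
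&=\sqrt{\det G_S}\ (2\pi)^{j/2}\ \mathbb E\prod_{i\in S}\big(\epsilon_i\langle g,v_i\rangle\big)_+ .
\end{aligned}$$
By Lemma 4,
$$\sum_\epsilon\gamma_{S,\epsilon}\,\mathbb E|F_{S,\epsilon}|=\det G_S .$$
For $S=\emptyset$, both sides equal $1$.

Every face $F=F_{S,\epsilon}$ has direction space $\{v_i:i\in S\}^\perp$. Jacobi's identity for complementary minors gives
$$\det G_S\cdot\det T_F=\det T\cdot\det\big(\langle T^{-1}v_i,v_l\rangle\big)_{i,l\in S}.$$
The last determinant is a principal minor of $UT^{-1}U^{\mathsf T}$, and it vanishes when the vectors are dependent. Summing over $S$,
$$\mathbb E\,\Lambda_k(K(R),T)=\det T\cdot e_j(UT^{-1}U^{\mathsf T})=\det T\cdot e_{n-k}(T^{-1})=e_k(T).\qquad∎$$

**Proof of Theorem A.** Write $M=UT^{-1}$, where $T=(M^{\mathsf T}M)^{-1/2}$ and $U^{\mathsf T}U=I$. The eigenvalues of $T$ are the $\sigma_i^{-1}$, and the body in (1) is $TK(\frac12,\dots,\frac12)$.

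By Lemma 3, $V_k(TK(r))$ is concave in each $r_i$ separately. Apply Jensen's inequality to one coordinate at a time, then Lemma 1, then Proposition 5:
$$V_k\big(TK(\tfrac12,\dots,\tfrac12)\big)\ \ge\ \mathbb E\,V_k(TK(R))\ \ge\ \mathbb E\,\Lambda_k(K(R),T)=e_k(T).$$
This proves (1). The inequality for sections is the case where $M=U$ is an isometry onto $H$, so that $T=I$.

Coordinate subspaces clearly give equality. Conversely, suppose $V_k(Q^m\cap H)=\binom nk$ for some $1\le k\le n$. Fix $i$ with $v_i\ne0$. Let $\phi(r)$ be the value of $V_k(K(\cdot))$ when the $i$-th coordinate is $r$ and all others are $\frac12$. Then
$$\binom nk=\phi(\tfrac12)\ge\mathbb E\phi(R_i)\ge\mathbb E\,V_k(K(R))=\binom nk.$$
Since $R_i$ has positive density on $(0,\infty)$, the concave function $\phi$ is affine there.

Suppose the vectors $v_l$, $l\neq i$, span $\mathbb R^n$. Then $\phi$ is eventually constant, and hence constant. This contradicts strict monotonicity of $V_k$, because for small $r$ the $i$-th slab cuts the body properly.

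Thus no nonzero $v_i$ lies in the span of the others. So $U$ has exactly $n$ nonzero rows, and its range $H$ is a coordinate subspace. ∎

## 5. Proof of Theorem B

Assume $m\ge2$ and put $k=\sum_i\alpha_i$. We deform the product of the bodies into their Minkowski sum. Along this deformation the volume of every face decreases, and Lemma 2 transfers this to $V_\alpha$.

For $-\frac1{m-1}<\rho\le1$, let $A_\rho$ be the positive semidefinite operator on $(\mathbb R^n)^m$ defined by
$$|A_\rho(x_1,\dots,x_m)|^2=\sum_i|x_i|^2+2\rho\sum_{i<l}\langle x_i,x_l\rangle .$$
It is continuous in $\rho$. For $\rho<1$, it is invertible and smooth in $\rho$.

Let $f(\rho)$ be the coefficient of $t^\alpha$ in the polynomial
$$V_k\big(A_\rho(t_1K_1\times\dots\times t_mK_m)\big),\qquad t_i>0 .$$
By polynomial interpolation, $f$ is a fixed finite linear combination of values of this polynomial. So $f$ is continuous in $\rho$ and in the bodies. By (F2), the same holds for its derivatives when $\rho<1$.

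By (F1), $f(0)=\prod_iV_{\alpha_i}(K_i)$. Since $|A_1x|=|x_1+\dots+x_m|$, the body $A_1(\prod_it_iK_i)$ is isometric to $\sum_it_iK_i$. Hence $f(1)=V_\alpha(K_1,\dots,K_m)$.

**The inequality.** First let the $K_i$ be polytopes. The faces of $A_\rho(\prod_it_iK_i)$ are the sets $A_\rho(\prod_it_iF_i)$, where $F=(F_1,\dots,F_m)$ is a tuple of faces of the $K_i$. Their external angles $\gamma_\rho(F)$ do not depend on $t$.

Choose an orthonormal basis of the direction space of each $F_i$. Write $I+E_F$ for the Gram matrix, in $\mathbb R^n$, of all these basis vectors together. Then
$$\Big|A_\rho\Big(\prod_it_iF_i\Big)\Big|=\sqrt{\det(I+\rho E_F)}\ \prod_it_i^{\dim F_i}|F_i| .$$
Apply Lemma 2 and compare the coefficients of $t^\alpha$:
$$f'(\rho)=\sum_{F:\ \dim F_i=\alpha_i}\gamma_\rho(F)\prod_i|F_i|\ \frac d{d\rho}\sqrt{\det(I+\rho E_F)}.\tag{6}$$
The symmetric matrix $E_F$ has zero diagonal. So the concave function $\rho\mapsto\log\det(I+\rho E_F)$ has derivative zero at $0$, and it is nonincreasing on $[0,1)$.

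Thus $f$ is nonincreasing on $[0,1]$. By approximation, this holds for arbitrary convex bodies. In particular $f(1)\le f(0)$, which is the desired inequality.

**Equality.** If the affine hulls are pairwise orthogonal, equality follows from the multiplicativity of $W$.

Conversely, assume $1\le\alpha_i\le\dim K_i$ and $f(1)=f(0)$. Then $f$ is constant on $[0,1]$, so $f''(0)=0$.

Let $\Theta_i$ be the gradient of $A\mapsto V_{\alpha_i}(AK_i)$ at $A=I$. If $K_i$ is a polytope, Lemma 2 gives
$$\Theta_i=\sum_{\dim F_i=\alpha_i}\gamma(F_i,K_i)\,|F_i|\,\Pi_{F_i}.$$
By (F2), $\Theta_i$ is therefore positive semidefinite for every convex body.

For polytopes, the angles $\gamma_\rho(F)$ are continuous in $\rho$, with $\gamma_0(F)=\prod_i\gamma(F_i,K_i)$. Moreover,
$$\sqrt{\det(I+\rho E_F)}=1-\frac{\rho^2}2\sum_{i<l}\operatorname{tr}(\Pi_{F_i}\Pi_{F_l})+O(\rho^3).$$
Dividing (6) by $\rho$ and letting $\rho\to0$ gives
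$$f''(0)=-\sum_{i<l}\operatorname{tr}(\Theta_i\Theta_l)\prod_{r\ne i,l}V_{\alpha_r}(K_r).$$
By (F2), this identity extends to all convex bodies. Each $V_{\alpha_r}(K_r)$ is positive, so $\operatorname{tr}(\Theta_i\Theta_l)=0$ for $i\ne l$. Hence the ranges of the $\Theta_i$ are pairwise orthogonal.

It remains to show that the range of $\Theta_i$ contains $K_i-K_i$. Equivalently, we show that every unit vector $u\in\ker\Theta_i$ is orthogonal to $K_i-K_i$. Put
$$D_s=I+(s-1)uu^{\mathsf T},\qquad\phi(s)=V_{\alpha_i}(D_sK_i).$$
The function $\phi$ is even, and it is convex by (F2) and (F3). Since $\phi'(1)=\langle\Theta_iu,u\rangle=0$, it is constant on $[-1,1]$. By analyticity, it is constant on $(0,\infty)$.

If $u$ were not orthogonal to $K_i-K_i$, then $K_i$ would contain an $\alpha_i$-dimensional simplex $\Delta$ whose direction space is not orthogonal to $u$. Then $\phi(s)\ge|D_s\Delta|\to\infty$, a contradiction. ∎

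**Proof of the Corollary.** Summing Theorem B over all $\alpha=(k,l)$ gives the first inequality. For the second, affine invariance lets us take $\mathcal E=B$. The sequence $(\kappa_j)$ is log-concave, so $\kappa_n\kappa_{n-k-l}\le\kappa_{n-k}\kappa_{n-l}$. By Steiner's formula and Theorem B,
$$\begin{aligned}
\kappa_n\operatorname{vol}(B+K+L)&=\sum_{k+l\le n}\kappa_n\kappa_{n-k-l}V_{(k,l)}(K,L)\\
&\le\sum_{k,l=0}^n\kappa_{n-k}V_k(K)\,\kappa_{n-l}V_l(L)=\operatorname{vol}(B+K)\operatorname{vol}(B+L).\qquad∎
\end{aligned}$$

## 6. Proof of Theorem C

For $j\ge2$, put
$$q_j=1-p_j=\frac{(j-1)\,\kappa_{j-1}^2}{j\,\kappa_j\,\kappa_{j-2}}.$$

**Bounds for $p_j$.** We have $q_{j+2}/q_j=j^2/(j^2-1)$, and $q_j\to1$ by Stirling's formula. Consider the ratios
$$q_j\Big/\frac{2j-2}{2j-1}\qquad\text{and}\qquad q_j\Big/\frac{2j-3}{2j-2}.$$
When $j$ is replaced by $j+2$, the first increases, because $j^2(2j+3)>(j+1)^2(2j-1)$. The second decreases, because $j^2(2j-3)<(j-1)^2(2j+1)$. Both tend to $1$. Therefore
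$$2j-2<\frac1{p_j}<2j-1.\tag{7}$$

**Necessity.** The second derivative of $r\mapsto W(rB)^p$ at $r=0$ is
$$p\big(2V_2(B)-(1-p)V_1(B)^2\big).$$
Since $V_k(B)=\binom nk\kappa_n/\kappa_{n-k}$, we have $2V_2(B)/V_1(B)^2=q_n$. So concavity forces $p\le p_n$.

For sufficiency it is enough to treat $p=p_n$, by monotonicity of power means.

**Sufficiency for $n=2$.** By Steiner's formula, $W(K)=a(K)^2+c$, where
$$a(K)=\operatorname{vol}(K+\tfrac12B)^{1/2}\ge\frac{\sqrt\pi}2,\qquad c=1-\frac\pi4.$$
The functional $a$ is concave by the Brunn–Minkowski inequality. The function $a\mapsto(a^2+c)^p$ is increasing, and its second derivative has the sign of $c-(1-2p)a^2$. For $p=1-2/\pi$, this is nonpositive when $a^2\ge\pi/4$. Hence $W^{p_2}$ is concave.

**Sufficiency for $n\ge3$.** By continuity, assume that $K$ and $L$ are full-dimensional. For $x\in(0,\infty)^2$, put $K_x=x_1K+x_2L$. Set $s=1/p_n-n$. By (7),
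$$s>1\qquad\text{and}\qquad s+j\ge\frac1{p_j}\quad(2\le j\le n).\tag{8}$$
Define
$$\omega_j=\frac{\Gamma(s+j+1)}{\Gamma(s)\,j!\,\kappa_j},\qquad P(t,x)=\sum_{j=0}^n\omega_j\,\kappa_jV_{n-j}(K_x)\,t^j .$$
Thus $P$ is obtained from the volume polynomial $\operatorname{vol}(tB+K_x)$ by multiplying the coefficient of $t^j$ by $\omega_j$. Euler's beta integral gives
$$W(K_x)=\int_0^1(1-t)^{s-1}P(t,x)\,dt.\tag{9}$$
By (8), for $2\le j\le n$,
$$\frac{\omega_j\,\omega_{j-2}}{\omega_{j-1}^2}=\frac{s+j}{s+j-1}\,q_j\le1.\tag{10}$$

We check that $P$ satisfies the hypotheses of (F4). Its coefficients are positive. Fix a partial derivative of order $n-2$ containing $a$ differentiations in $t$. Applied to the volume polynomial and to $P$, it produces quadratic forms in $(t,x)$ with respective matrices
$$\begin{pmatrix}d&b^{\mathsf T}\\ b&C\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}\omega_{a+2}\,d&\omega_{a+1}b^{\mathsf T}\\ \omega_{a+1}b&\omega_aC\end{pmatrix},$$
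where $d>0$. The first matrix has only one positive eigenvalue, so its Schur complement satisfies $C-bb^{\mathsf T}/d\preceq0$. By (10),
$$\omega_aC\ \preceq\ \omega_a\frac{bb^{\mathsf T}}d\ \preceq\ \frac{\omega_{a+1}^2}{\omega_{a+2}}\frac{bb^{\mathsf T}}d .$$
So the second matrix also has only one positive eigenvalue. By (F4), $P^{1/n}$ is concave on the positive orthant.

Since $s>1$, the integrand in (9), raised to the power $1/(n+s-1)$, is a weighted geometric mean of the concave functions $1-t$ and $P^{1/n}$. It is therefore concave in $(t,x)$.

By the Borell–Brascamp–Lieb inequality [7], if $F^{1/N}$ is concave on a convex domain and $N>0$, then the integral of $F$ over one real variable has a concave $1/(N+1)$-th power. Applying this to (9) shows that
$$x\mapsto W(K_x)^{1/(n+s)}=W(K_x)^{p_n}$$
is concave. By continuity it is concave on the segment from $(1,0)$ to $(0,1)$, which proves Theorem C. ∎

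## References

1. D. Alonso-Gutiérrez, M. A. Hernández Cifre, J. Yepes Nicolás, *Further inequalities for the (generalized) Wills functional*, Commun. Contemp. Math. 23 (2021).
2. S. Artstein-Avidan, D. Florentin, Y. Ostrover, *Remarks about mixed discriminants and volumes*, Commun. Contemp. Math. 16 (2014).
3. U. Betke, W. Weil, *Isoperimetric inequalities for the mixed area of plane convex sets*, Arch. Math. 57 (1991).
4. K. J. Böröczky, D. Hug, *A reverse Minkowski-type inequality*, Proc. Amer. Math. Soc. 148 (2020).
5. K. J. Böröczky, D. Hug, *Reverse Alexandrov–Fenchel inequalities for zonoids*, Commun. Contemp. Math. 24 (2022); arXiv:2106.13143.
6. P. Brändén, J. Huh, *Lorentzian polynomials*, Ann. of Math. 192 (2020).
7. H. J. Brascamp, E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation*, J. Funct. Anal. 22 (1976).
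8. J. Cheeger, W. Müller, R. Schrader, *On the curvature of piecewise flat spaces*, Comm. Math. Phys. 92 (1984).
9. M. Fradelizi, M. Madiman, A. Zvavitch, *Sumset estimates in convex geometry*, Int. Math. Res. Not. (2024).
10. H. Hadwiger, *Das Wills'sche Funktional*, Monatsh. Math. 79 (1975).
11. D. Hug, R. Schneider, *Reverse inequalities for zonoids and their application*, Adv. Math. 228 (2011).
12. M. Kanter, *Unimodality and dominance for symmetric random vectors*, Trans. Amer. Math. Soc. 229 (1977).
13. R. Karasev, *Rogers's proof of Vaaler's theorem*, arXiv:2505.16247.
14. C. A. Rogers, G. C. Shephard, *Some extremal problems for convex bodies*, Mathematika 5 (1958).
15. R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.
16. J. D. Vaaler, *A geometric inequality with applications to linear forms*, Pacific J. Math. 83 (1979).
17. M. Zwierzyński, *A sharp surface-area extension of Vaaler's theorem*, arXiv:2609.27798.
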